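\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\bv}{\mathbf v}
\newcommand{\sd}{\mathsf d}
\newcommand{\pp}{\mathsf p}
\newcommand{\sN}{\mathsf N}
\newcommand{\sm}{\mathsf m}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title{\large\bf On exponential mixing for geodesic flows on rank $1$ manifolds without focal points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $M$ be a smooth closed rank $1$ manifold without focal points, of any dimension at least two. The measure of maximal entropy of its geodesic flow is known to be mixing, and even Bernoulli. We prove that it is exponentially mixing for H\"older observables. We also obtain an exponentially small relative error in the asymptotic formula for the number of closed geodesics.
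\end{abstract}

\section{Introduction}

Geodesic flows in negative curvature are the basic examples of chaotic flows. It is natural to ask which of their statistical properties survive when the curvature is allowed to vanish or to change sign, so that hyperbolicity is no longer uniform.

Throughout, $M$ is a closed connected $C^\infty$ Riemannian manifold with $\dim M\ge2$, $\phi^t$ is the geodesic flow on $SM$, and $h$ is its topological entropy. We say that $M$ has {\bf no focal points} if every nonzero Jacobi field with $J(0)=0$ satisfies $\frac{d}{dt}\|J\|^2>0$ for $t>0$. Nonpositively curved manifolds have this property. A unit vector has {\bf rank $1$} if its geodesic carries no nonzero parallel perpendicular Jacobi field, and $M$ has rank $1$ if such a vector exists. The following result is due to Knieper \cite{Kn} in nonpositive curvature.

\begin{theorem}[Liu--Wang--Wu \cite{LWW}]\label{unique}
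If $M$ has rank $1$ and no focal points, then $\phi^t$ has a unique measure of maximal entropy $\mu_{\max}$, and this measure is ergodic.
\end{theorem}

Extending a theorem of Babillot \cite{Ba}, Liu, Liu and Wang \cite{LLW} proved that $\mu_{\max}$ is mixing, and that it is Bernoulli on surfaces. Call and Thompson \cite{CT} proved the Bernoulli property in nonpositive curvature. Without focal points, Chen, Kao and Park \cite{CKP} obtained the Kolmogorov property, and Wu \cite{Wu} the Bernoulli property, in every dimension. None of these results gives a rate of mixing.

For Anosov flows, exponential rates go back to Dolgopyat \cite{Do}. Liverani \cite{Li} treated the volume of a contact flow, Giulietti, Liverani and Pollicott \cite{GLP} its measure of maximal entropy under a bunching condition, and Tsujii and Zhang \cite{TZ} all smooth mixing Anosov flows in dimension three. Stoyanov treated Gibbs measures of contact Anosov flows having a Pesin set with exponential tails \cite{St1}, and removes that hypothesis in the preprint \cite{St2}. Beyond uniform hyperbolicity, Li and Liu \cite{LL} obtain superpolynomial mixing of maximal measures for an open dense set of three-dimensional flows with positive entropy. For the Liouville measure of certain nonpositively curved surfaces, polynomial rates are known \cite{LMM}. To our knowledge, no rate for $\mu_{\max}$ was known on general rank $1$ manifolds, even on nonpositively curved surfaces.

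In this article we prove exponential mixing under the hypotheses of Theorem \ref{unique} alone. The results are stated in Section \ref{results}. Section \ref{geometry} constructs a Markov box at a rank $1$ vector, and Section \ref{measure} describes $\mu_{\max}$ as a suspension over it. Section \ref{cross}, the main part, studies the cross ratio. The two theorems are proved in Sections \ref{mixing} and \ref{counting}.

\section{Main results}\label{results}

Write $\|\cdot\|_{C^\alpha}$ for the H\"older norm on $SM$.

\begin{theorem}\label{A}
Let $M$ have rank $1$ and no focal points. For every $\alpha\in(0,1]$ there are $C,c>0$ such that, for all $f_1,f_2\in C^\alpha(SM)$ and $t\ge0$,
\[
\Big|\int f_1\cdot(f_2\circ\phi^t)\,d\mu_{\max}-\int f_1\,d\mu_{\max}\int f_2\,d\mu_{\max}\Big|\le Ce^{-ct}\|f_1\|_{C^\alpha}\|f_2\|_{C^\alpha}.
\]
\end{theorem}

Let $\mathcal P(T)$ be the number of free homotopy classes that contain an oriented closed geodesic of length at most $T$. Margulis's formula $\mathcal P(T)\sim e^{hT}/hT$ was extended to rank $1$ nonpositive curvature by Ricks \cite{Ri}, and to our setting by Wu \cite{Wu}. We add an error term.

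\begin{theorem}\label{B}
Let $M$ have rank $1$ and no focal points. There is $c>0$ such that
\[
\mathcal P(T)=\int_2^{e^{hT}}\frac{du}{\log u}+O\big(e^{(h-c)T}\big).
\]
\end{theorem}

The proofs use a tower in the sense of Young \cite{Yo}, with a base modelled on the nice sets of one-dimensional dynamics \cite{RL}. They also use Dolgopyat's method of majorants \cite{Do}, at scales that depend on the orbit as in \cite{St1,TZ}. The passage to Theorem \ref{B} follows Pollicott and Sharp \cite{PS}.

The main new step is Proposition \ref{drift}. In higher dimension the derivative cocycle is not conformal, and exponential returns to Pesin sets can fail for H\"older cocycles \cite{GS}. We avoid Lyapunov exponents. Instead we show that the distortion of the mixed Hessian of the distance function satisfies a drift inequality, of the kind familiar for Markov chains \cite{MT}. This uses derivatives of high order, as Yomdin's theory does, so the smoothness of the metric matters. We make no claim about other equilibrium states.

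Below, $C$ and $c$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such factors.

\section{Some geometric properties near a rank $1$ vector}\label{geometry}

Let $X$ be the universal cover, $\Gamma$ the deck group, and $\overline X=X\cup X(\infty)$ the compactification with the cone topology. Fix $o\in X$ and a rank $1$ vector $\bv_0\in S_oX$ whose geodesic meets $\Gamma o$ only at $o$. This is possible because rank $1$ is an open condition and $\Gamma o$ is countable. For $x\in X$ put $\beta_x=d(\cdot,x)-d(o,x)$. For $x\in X(\infty)$ let $\beta_x$ be the Busemann function vanishing at $o$. We use the following standard facts \cite{Es,OS,Pe}; see also \cite[Section 2]{Wu}.

\begin{itemize}
\item[(G1)] The second fundamental form of the sphere of radius $t$ with outer normal $\bv$ is nonnegative and uniformly bounded for $t\ge1$. As $t\to\infty$ it decreases to a form $\mathcal U(\bv)$ that is continuous in $\bv$. The vector $\bv$ has rank $1$ exactly when $\mathcal U(\bv)+\mathcal U(-\bv)$ is positive definite on $\bv^\perp$.
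\item[(G2)] For $z\ne x$, both $\beta_x(z)$ and $\nabla\beta_x(z)$ are continuous in $(z,x)\in X\times\overline X$. The endpoints of a geodesic depend continuously on its initial vector.
\item[(G3)] Two distinct geodesics with the same endpoints bound a flat strip.
\end{itemize}

Let $\Sigma$ be a small disc $\exp_o\{z\perp\bv_0:|z|\le R_0\}$, with the Euclidean coordinate $z$. For a large constant $T_0$ put
\[
\C_t^\pm=\{x\in\overline X: d(o,x)\ge T_0,\ \measuredangle_o(x,\pm\bv_0)<t\},\quad U_t=\C^-_t\cap X(\infty),\quad V_t=\C^+_t\cap X(\infty).
\]

\begin{lemma}\label{crossing}
For small $R_0$ there are $t_0>0$, $c_0\in(0,1)$ and $K\ge1$ with the following property. Let $t\le t_0$, $y\in\C_t^-$ and $x\in\C_t^+$. On $\Sigma$, the functions $\beta_x,\beta_y$ have $K$-Lipschitz gradients, and their sum is $c_0$-strongly convex. There is a unique geodesic from $y$ to $x$. It crosses $\Sigma$ at the minimum point $z(y,x)$ of this sum. The point $z(y,x)$ is continuous in $(y,x)$, and $|z(y,x)|\le Kt$.
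\end{lemma}

\begin{proof}
First take $x,y\in X$. By the upper bound in (G1), the vectors $-\nabla\beta_x$ and $\nabla\beta_y$ are $O(t+R_0)$-close to $\bv_0$ on $\Sigma$. By the rest of (G1), the Riemannian Hessian of $\beta_x+\beta_y$ is uniformly positive on $T\Sigma$. Passing to the coordinate $z$ changes it by $O(|\nabla\beta_x+\nabla\beta_y|)$, which is small. These bounds extend to points at infinity by (G2).

The gradient of the sum at $0$ has norm at most $2t$, so the minimum is interior and satisfies $|z|\le2t/c_0$. At that point the unit vectors $-\nabla\beta_x$ and $\nabla\beta_y$ have the same tangential part and point to the same side of $\Sigma$, so they are equal. This gives the geodesic. It has rank $1$ by (G1), so it is unique by (G3). Continuity follows from the uniqueness of the minimum.
\end{proof}

Let $d(p,q)=\ell\ge1$. The derivative in $q$ of the unit vector at $p$ pointing to $q$ is zero along the geodesic and is $J(\ell)^{-1}$ in the normal directions. Here $J$ is the Jacobi tensor with $J(0)=0$ and $J'(0)=I$. Since there are no focal points, $(J^*J)^{-1}$ decreases. It is integrable on $[1,\infty)$ by Green's construction of the stable Jacobi tensor. Dini's theorem therefore gives
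\begin{equation}\label{jac}
\|J(\ell)^{-1}\|\to0\quad\text{as }\ell\to\infty,\text{ uniformly over all geodesics.}
\end{equation}
The derivatives of $\phi^\ell$ of order at most $k$ are bounded by $e^{C_k\ell}$. Hence $\|J(\ell)\|\le e^{C\ell}$ and, by the inverse function theorem, the derivatives of $d$ at $(p,q)$ of order at most $k$ are bounded by $e^{C_k\ell}$, after enlarging $C_k$.

For a small $\rho>0$ let $\C^\pm=\C^\pm_{5\rho}$, and let $\B\subset\Sigma$ be the closed ball of radius $5K\rho$ about $0$. We identify a pair in $U_{5\rho}\times V_{5\rho}$ with its geodesic. An element $\gamma\ne1$ of $\Gamma$ is a {\bf return} of a set $B'\subset U_{4\rho}\times V_{4\rho}$ if some geodesic in $B'\cap\gamma B'$ crosses $\gamma\B$ later than $\B$. For $p,q\in\B$ put
\[
S_\gamma(p,q)=d(p,\gamma q),\qquad H_\gamma=\partial_p\partial_qS_\gamma,\qquad D(\gamma)=\sup_{\B\times\B}\|H_\gamma\|.
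\]

\begin{lemma}\label{return}
If $\rho$ is small, every return $\gamma$ of $U_{4\rho}\times V_{4\rho}$ has the following properties. The sets $\gamma(\B\cup\C^+)$ and $\gamma^{-1}(\B\cup\C^-)$ lie in $\C^+$ and $\C^-$ respectively, and have angular diameter at most $\rho/5$ as seen from $o$. Moreover $D(\gamma)\le c_0/4$ and $\|H_\gamma^{-1}\|\le e^{Cd(o,\gamma o)}$.
\end{lemma}

\begin{proof}
By the choice of $\bv_0$, the minimum of $d(o,\gamma o)$ over all returns tends to infinity as $\rho\to0$. Let $(\xi,\eta)$ be a geodesic witnessing the return. It is $O(\rho)$-close to $\bv_0$ where it crosses $\B$, and to $\gamma\bv_0$ where it crosses $\gamma\B$. Thus $\gamma^{\pm1}o\in\C^\pm_{C\rho}$.

For $x\in\C^+$, Lemma \ref{crossing} shows that the geodesic from $o$ to $\gamma x$ passes within $C\rho$ of $\gamma o$. By \eqref{jac}, $\measuredangle_o(\gamma x,\gamma o)\le\rho/10$ when $\rho$ is small, and the same holds for $x\in\B$. Taking $x=\gamma^{-1}\eta$ shows that these directions lie within $5\rho$ of $\bv_0$. The argument for $\gamma^{-1}$ is symmetric. Finally, the segment from $p$ to $\gamma q$ is almost perpendicular to both discs, so the bounds on $H_\gamma$ follow from those on $J$.
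\end{proof}

Fix such a $\rho$, much smaller than the injectivity radius.

\begin{proposition}\label{nice}
There are open sets $U,V$ with $U_\rho\subset U\subset U_{2\rho}$ and $V_\rho\subset V\subset V_{2\rho}$ such that every return $\gamma$ of $B=U\times V$ satisfies $\gamma V\subset V$ and $\gamma^{-1}U\subset U$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ consist of the returns $\gamma$ of $U_{4\rho}\times V_{4\rho}$ for which $\gamma^{-1}U_{4\rho}$ meets $U_{3\rho}$. By Lemma \ref{return}, these satisfy $U_{4\rho}\subset\gamma U_{4\rho}$.

Suppose $\gamma\ne\gamma'$ lie in $\mathcal R$ and $\gamma V_{4\rho}$ meets $\gamma'V_{4\rho}$. A geodesic from $U_{4\rho}$ to this intersection lies in both translated boxes. So one of $\gamma^{-1}\gamma'$ and $\gamma'^{-1}\gamma$ is a return, say the first. It belongs to $\mathcal R$, because $\gamma'^{-1}\gamma U_{4\rho}\supset\gamma'^{-1}U_{4\rho}$.

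Put $V^0=V_\rho$. Let $V^{n+1}$ be the union of $V_\rho$ and of those sets $\gamma V^n$, $\gamma\in\mathcal R$, that meet $V_\rho$. These open sets increase and stay in $V_{2\rho}$. Their union $V$ satisfies $\gamma V\subset V$ whenever $\gamma\in\mathcal R$ and $\gamma V$ meets $V_\rho$.

We show by induction on $m+n$ that $\gamma\in\mathcal R$ and $\gamma V^n\cap V^m\ne\emptyset$ imply $\gamma V\subset V$. We may assume that $\gamma V$ misses $V_\rho$. Then $m\ge1$, and $\gamma V^n$ meets some $\gamma'V^{m-1}$ that meets $V_\rho$, with $\gamma'\in\mathcal R\setminus\{\gamma\}$. If $\gamma'^{-1}\gamma\in\mathcal R$, the induction hypothesis gives $\gamma V\subset\gamma'V\subset V$. If $\gamma^{-1}\gamma'\in\mathcal R$, it gives $\gamma'V\subset\gamma V$, contrary to our assumption.

Construct $U$ in the same way with time reversed. A return $\gamma$ of $U\times V$ lies in $\mathcal R$, and $\gamma V$ meets $V$. Hence $\gamma V\subset V$, and symmetrically $\gamma^{-1}U\subset U$.
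\end{proof}

A geodesic {\bf visits} $\gamma$ if it lies in $\gamma B$. Visits are ordered by the time of crossing $\gamma\B$. For a return $\gamma$ of $B$ we have $B\cap\gamma B=U\times\gamma V$. All these geodesics visit $\gamma$ after $1$, since by Lemma \ref{return} $\gamma^{-1}$ is not a return.

Let $\A$ be the set of returns of $B$ that are not products of two returns. We call them {\bf letters}, and identify a word $w=a_1\cdots a_n$ with the product in $\Gamma$. By the preceding paragraph, $U\times wV$ consists exactly of the geodesics in $B$ whose next $n$ visits are $a_1,a_1a_2,\dots,w$. In particular, different words are different elements of $\Gamma$. Put $|w|=n$, $\ell(a)=d(o,ao)$, $\ell(w)=\sum\ell(a_i)$ and $D(\emptyset)=1$.

Let $w,v$ be nonempty words and $z=z(w^{-1}p,vq)\in\B$. Then $z$ minimizes $S_w(p,\cdot)+S_v(\cdot,q)$, and the minimum is $S_{wv}(p,q)$. Differentiating gives
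\begin{equation}\label{compose}
\partial_1S_{wv}(p,q)=\partial_1S_w(p,z),\qquad \partial_qz=-(\partial_2^2S_w+\partial_1^2S_v)^{-1}H_v(z,q),\qquad H_{wv}=H_w\,\partial_qz .
\end{equation}
Thus $D(wv)\le D(w)D(v)/c_0$. Lemma \ref{return} and induction now give, for some constant $C_0$,
\begin{equation}\label{contract}
\|\partial_qz\|\le4^{-|v|},\qquad D(uwv)\le4^{-|u|-|v|}D(w),\qquad \|H_{wv}(p,q)\|\ge e^{-C_0\ell(v)}\|H_w(p,z)\|.
\end{equation}
The middle inequality also holds with empty words, and $\|H_v\|\ge e^{-C_0\ell(v)}$. The set $w(\B\cup\C^+)$ has angular diameter $O(D(w))$, because a ray from $o$ to it crosses $w\B$. Each of these statements has a mirror image, obtained by reversing time.

\section{The measure of maximal entropy as a suspension}\label{measure}

For $y\in\C^-$ and $x\in\C^+$ put $\langle y,x\rangle=\min_\B(\beta_y+\beta_x)$. This function is bounded. When $y\in X$ it equals $\beta_x(y)-d(o,y)$.

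We recall the description of $\mu_{\max}$ in \cite{LWW}. The Patterson--Sullivan measure $\mu_o$ has full support in $X(\infty)$ and satisfies
\[
\mu_o(\gamma E)=\int_Ee^{-h\beta_\eta(\gamma^{-1}o)}\,d\mu_o(\eta).
\]
On the geodesics of $B$, the lift of $\mu_{\max}$ is a multiple of $e^{-h\langle\xi,\eta\rangle}d\mu_o(\xi)\,d\mu_o(\eta)\,dt$.

Let $\pi(\xi,\eta)$ be the tangent vector of the geodesic $(\xi,\eta)$ at the point where $\beta_\eta=0$. Then $\pi(B)$ projects injectively to a section of the flow. Almost every geodesic of $B$ has a two-sided sequence $\omega=(a_i)$ of return letters, where $a_1$ is the first return. Conversely, by \eqref{contract}, any sequence determines a point $\eta(\omega)\in\overline V$ through $a_1,a_2,\dots$ and a point $\xi(\omega)\in\overline U$ through $a_0,a_{-1},\dots$.

By ergodicity, $(\phi^t,\mu_{\max})$ is therefore isomorphic to a suspension over the shift $\sigma$ on $\A^{\mathbb Z}$. The base measure $\nu$ is the normalization of $e^{-h\langle\xi,\eta\rangle}d\mu_o\,d\mu_o$ on $B$. The roof function $\tau\ge1$ depends only on $a_1,a_2,\dots$. For a one-sided sequence $\omega$ and a word $u$ of length $n$, its Birkhoff sum is
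\begin{equation}\label{roof}
\tau_n(u\omega)=\beta_{\eta(\omega)}(u^{-1}o)=d(o,uo)+\langle u^{-1}o,\eta(\omega)\rangle .
\end{equation}

Let $\F_j$ be generated by the $a_i$ with $i\le j$, and write $w_{i,j}=a_{i+1}\cdots a_j$. The density of $\nu$ is bounded above and below, so
\begin{equation}\label{gibbs}
\nu(w_{j,j+|v|}=v\mid\F_j)\asymp\mu_o(vV)\asymp e^{-hd(o,vo)}.
\end{equation}
The mirror statement holds for conditioning on the future.

Let $O\subset SM$ be the projection of a small open neighbourhood of $\bv_0$, all of whose vectors lie on geodesics of $B$, close to their crossing of $\B$. Then $\mu_{\max}(O)>0$. Call $\gamma\in\Gamma$ {\bf avoiding} if some geodesic segment, whose tangent vectors project outside $O$, has its ends within $\operatorname{diam}M+1$ of $o$ and $\gamma o$. Every letter is avoiding.

\begin{lemma}\label{gap}
The number of avoiding elements with $d(o,\gamma o)\le T$ is $O(e^{(h-c)T})$.
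\end{lemma}

\begin{proof}
Consider the avoiding elements with $T\le d(o,\gamma o)\le T+1$, and fix a small $\delta>0$. Segments that stay $\delta$-close in $M$ have lifts that stay $\delta$-close. So a $(T-C,\delta)$-Bowen ball contains the initial vectors of boundedly many of our segments, and a fixed proportion of these vectors is $(T-C,\delta)$-separated.

Suppose their upper exponential growth rate were at least $h$. The construction in Misiurewicz's proof of the variational principle \cite[Theorem 8.6]{Wa} would then give a flow-invariant measure of entropy at least $h$, carried by the closed set $SM\setminus O$. This contradicts Theorem \ref{unique}.
\end{proof}

By \eqref{gibbs} and Lemma \ref{gap}, the length of the next letter has a uniformly bounded conditional exponential moment. Jensen's inequality gives, for small $t\ge0$,
\begin{equation}\label{moment}
\E\big[e^{t\ell(a_{j+1})}\mid\F_j\big]\le e^{Ct},\qquad \int e^{t\tau_n}d\nu\le e^{Ctn}.
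\end{equation}

\section{The cross ratio}\label{cross}

The cross ratio of $y_1,y_2\in\C^-$ and $x_1,x_2\in\C^+$ is the alternating sum
\[
\langle y_1,x_1\rangle-\langle y_1,x_2\rangle-\langle y_2,x_1\rangle+\langle y_2,x_2\rangle.
\]
In \cite{Ba,LLW}, mixing is deduced from its qualitative behaviour. We need its exact order of magnitude when $x_1,x_2\in w\overline V$. We shall see that this is at most $D(w)$ for all words, and comparable to $D(w)$ for most of them.

\begin{lemma}\label{expansion}
Let $w$ be a nonempty word, $y\in\C^-$ and $\eta\in\overline V$. Put
\[
E_w(p,q)=S_w(p,q)-S_w(p,0)-S_w(0,q)+S_w(0,0).
\]
Then
\[
\langle y,w\eta\rangle=\langle y,wo\rangle+E_w\big(z(y,wo),z(w^{-1}o,\eta)\big)+O(D(w)^2).
\]
\end{lemma}

\begin{proof}
Put $F=\beta_y+\beta_{wo}$ and $G=S_w(0,\cdot)+\beta_\eta$. For $p\in\B$, Lemma \ref{crossing} gives
\begin{equation}\label{bus}
\beta_{w\eta}(p)=\min_q\,[S_w(p,q)+\beta_\eta(q)]-\min G=\beta_{wo}(p)+\min_q\,[G(q)+E_w(p,q)]-\min G.
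\end{equation}
Hence $\langle y,w\eta\rangle=\min_{p,q}[F(p)+G(q)+E_w(p,q)]-\min G$. The functions $F$ and $G$ are strongly convex, with minima at $z(y,wo)$ and $z(w^{-1}o,\eta)$, and $E_w$ is $CD(w)$-Lipschitz. The formula follows.
\end{proof}

Let $\eta_0$ be the forward endpoint of $\bv_0$. The next lemma says that a bounded number of letters can steer the crossing point anywhere in a ball of definite size.

\begin{lemma}\label{steer}
There is $\rho_1>0$ such that the balls $I(y)$ of radius $\rho_1$ about $z(y,\eta_0)$, $y\in\C^-$, lie in $\B$ and have the following properties.
\begin{enumerate}
\item There is a word $v_*$ with $z(y,v_*x)\in I(y)$ for all $y\in\C^-$ and $x\in\B\cup\C^+$.
\item For each $\delta>0$ there is a finite set $\mathcal V_\delta$ of words of equal length such that, given $y\in\C^-$ and $q\in I(y)$, some $v\in\mathcal V_\delta$ satisfies $|z(y,vx)-q|\le\delta$ for all $x\in\B\cup\C^+$.
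\end{enumerate}
\end{lemma}

\begin{proof}
Let $e(y,q)$ be the endpoint of the geodesic from $y$ through $q$. It is uniformly continuous, and equals $\eta_0$ at $q=z(y,\eta_0)$. So for small $\rho_1$ and $q\in I(y)$ we have $e(y,q)\in V_\rho$, and then $q=z(y,e(y,q))$.

The sets $vV$ with $|v|=n$ cover almost all of $V$, hence a dense subset. The diameters in $\overline X$ of the sets $v(\B\cup\C^+)$ tend to zero uniformly as $n\to\infty$. Both statements now follow from the compactness of $\overline V$ and the uniform continuity of $z$.
\end{proof}

\subsection*{Higher derivatives}

Fix a letter $a_*$ and put $n_*=|v_*|+1$. By \eqref{gibbs} and \eqref{moment}, there are $p_*>0$ and $E_0$ such that, given any past, the next letters spell $v_*a_*$ with probability at least $p_*$, and $\E[C_0\ell(a_{j+1})\mid\F_j]\le E_0$. Choose an integer $r\ge2$ with
\begin{equation}\label{r}
p_*(r-1)\log2\ge n_*(E_0+1)+1.
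\end{equation}
Long excursions from $B$ may create large derivatives. To keep track of them, take $\kappa\in(0,1)$ and $\Theta_0\ge1$, and define
\[
\Theta(\emptyset)=\Theta_0,\qquad\Theta(wa)=\max\{\Theta_0,\ \Theta(w)-\kappa,\ \ell(a)\}.
\]

\begin{lemma}\label{smooth}
There are $B_0\ge1$ and $\kappa$, independent of $\Theta_0$, with $e^{B_0\kappa}\le2$ and the following property. For each nonempty word $w$, letter $a$ and $p\in\B$, the map $z(q)=z(w^{-1}p,aq)$ satisfies $\|\nabla^kz\|\le e^{B_0\Theta(wa)}$ for $k\le r$.
\end{lemma}

\begin{proof}
Put $s_k(w)=\sup\|\partial_2^{k+1}S_w\|$. We prove by induction on $k$ that, for some $B_k$ and all small $\kappa$, we have $s_k(w)\le e^{B_k\Theta(w)}$ and $\|\nabla^kz\|\le e^{B_k\Theta(wa)}$. The case $k=1$ is known. For $k\geq2$, differentiate $k$ times in $q$ the identities
\[
\partial_2S_w(p,z)+\partial_1S_a(z,q)=0,\qquad\partial_2S_{wa}(p,q)=\partial_2S_a(z,q).
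\]
The terms not containing $\nabla^kz$ or $\partial_2^{k+1}S_w$ are polynomials in derivatives of $S_a$ and in quantities already estimated. Since $\Theta(w)\le2\Theta(wa)$, there is $B'$ with
\[
\|\nabla^kz\|\le c_0^{-1}4^{-k}s_k(w)+e^{B'\Theta(wa)},\qquad s_k(wa)\le\tfrac14s_k(w)+e^{B'\Theta(wa)},
\]
and also $s_k(a)\le e^{B'\Theta(a)}$. If $e^{B'\kappa}\le2$, induction on $|w|$ gives $s_k(w)\le2e^{B'\Theta(w)}$. As $\Theta\ge1$, constant factors can be absorbed into $B_k$. Finally take $B_0=\max_{k\le r}B_k$ and decrease $\kappa$.
\end{proof}

For a nonempty word $w$ let $\varphi_{w,p}(q)=\partial_1S_w(p,q)$, so that $\nabla\varphi_{w,p}=H_w(p,\cdot)$. By \eqref{compose}, $\varphi_{wa,p}=\varphi_{w,p}\circ z$. Put
\[
R(w)=C_*e^{B_0\Theta(w)},\qquad n_k(w,p)=R(w)^{1-k}\sup_\B\|\nabla^k\varphi_{w,p}\|\quad(1\le k\le r).
\]
Note that $R(w)\le2R(wa)$. The chain rule and Lemma \ref{smooth} give
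\[
\sup\|\nabla^k\varphi_{wa,p}\|\le4^{-k}\sup\|\nabla^k\varphi_{w,p}\|+C_r\sum_{1\le j<k}\big(R(wa)/C_*\big)^{k-j}\sup\|\nabla^j\varphi_{w,p}\|.
\]
Fixing $C_*\geq1$ large in terms of $r$, we obtain
\begin{equation}\label{LY}
n_k(wa,p)\le2^{-k}n_k(w,p)+\tfrac12\max_{j<k}n_j(w,p),
\end{equation}
where the last term is absent for $k=1$.

\subsection*{The drift inequality}

Put $A=(E_0+2)/\kappa$. Choose $\Theta_0$ so large that $A\,\E[(\ell(a_{j+1})-\Theta_0)_+\mid\F_j]\le1$. For a nonempty set $P\subset\B$ define
\[
\sN_P(w)=\sup_{p\in P}\max_{k\le r}n_k(w,p),\qquad \sm_P(w)=\sup_{p\in P}\inf_{q\in\B}\|H_w(p,q)\|,\qquad W_P(w)=\frac{\sN_P(w)}{\sm_P(w)}e^{A\Theta(w)},
\]
and $W_P(\emptyset)=1$. By \eqref{LY} and \eqref{contract},
\[
\sN_P(wa)\le\sN_P(w),\qquad\sm_P(wa)\ge e^{-C_0\ell(a)}\sm_P(w).
\]
Since $\sm_\B\le D\le\sN_\B$, it follows that
\begin{equation}\label{lower}
D(wv)\ge e^{-C_0\ell(v)}D(w)/W_\B(w).
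\end{equation}

\begin{proposition}\label{drift}
There are $\vartheta>0$, $\lambda<1$ and $C$ such that, for all $P$, $i\le j$ and $n\ge0$,
\[
\E\big[W_P(w_{i,j+n})^\vartheta\mid\F_j\big]\le C\lambda^nW_P(w_{i,j})^\vartheta+C.
\]
\end{proposition}

\begin{proof}
We have $W_P(a)\le Ce^{C\ell(a)}$, so by \eqref{moment} we may assume that $w=w_{i,j}$ is nonempty. All probabilities below are conditional on $\F_j$, and all constants are independent of $w$ and $P$. Appending a letter $a$ increases $\log W_P$ by at most
\[
\chi(a)=C_0\ell(a)+A(\ell(a)-\Theta_0)_+ .
\]
This variable has conditional mean at most $E_0+1$ and a bounded exponential moment. We first find $\lambda_0<1$, $n_1$, and an integer $n(w)\in[1,n_1]$ such that
\begin{equation}\label{step}
\E\big[W_P(w_{i,j+n(w)})^\vartheta\big]\le\lambda_0W_P(w)^\vartheta+C.
\end{equation}
In Cases I and II we use the following fact: if $\E\Xi\le-1$ and $|\Xi|$ has a bounded exponential moment, then $\E e^{\vartheta\Xi}\le1-\vartheta/2$ for small $\vartheta$. A small constant $\delta$ is fixed in Case II.

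\medskip
$\bullet$ {\bf Case I.} $\Theta(w)\ge\Theta_0+\kappa$.

Here $\Theta(wa)\le\Theta(w)-\kappa+(\ell(a)-\Theta_0)_+$. So $\log W_P$ increases by at most $\chi(a)-A\kappa$, which has mean at most $-1$. Take $n(w)=1$.

\medskip
$\bullet$ {\bf Case II.} $\Theta(w)<\Theta_0+\kappa$, and $\|H_w(p,q)\|\le\delta\sN_P(w)$ for all $p\in P$ and $q\in I(w^{-1}p)$.

By Lemma \ref{steer}(1) and \eqref{compose}, $\|\nabla\varphi_{wv_*,p}\|\le\delta\sN_P(w)$ on all of $\B$, for every $p\in P$. Also $n_r(wv_*,p)\le\sN_P(w)$, and $R(wv_*)$ is bounded independently of $\delta$. Use the interpolation inequality on $\B$,
\[
\sup\|\nabla^k\varphi\|\le\varepsilon\sup\|\nabla^r\varphi\|+C_\varepsilon\sup\|\nabla\varphi\|\qquad(1\le k<r).
\]
It allows us to fix $\delta$ so that $n_k(wv_*,p)\le2^{-r}\sN_P(w)$ for all $k<r$. Then \eqref{LY} gives
\[
\sN_P(wv_*a_*)\le2^{1-r}\sN_P(w).
\]
So over the next $n_*$ letters, $\log W_P$ increases by at most the sum of their $\chi$'s, less $(r-1)\log2$ if they spell $v_*a_*$. By \eqref{r}, this bound has mean at most $-1$. Take $n(w)=n_*$.

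\medskip
$\bullet$ {\bf Case III.} $\Theta(w)<\Theta_0+\kappa$, and $\|H_w(p,q)\|>\delta\sN_P(w)$ for some $p\in P$ and $q\in I(w^{-1}p)$.

Now $R(w)$ is bounded by a constant $R_1$, so $H_w(p,\cdot)$ is $R_1\sN_P(w)$-Lipschitz. Its norm is therefore at least $\delta\sN_P(w)/2$ within distance $\delta/(2R_1)$ of $q$. By Lemma \ref{steer}(2) and \eqref{contract}, some word $v$ in the fixed finite set $\mathcal V_{\delta/(2R_1)}$ satisfies
\[
\sm_P(wv)\ge e^{-C_0\ell(v)}\delta\sN_P(w)/2.
\]
Hence $W_P(wv)\le C$. The next letters spell $v$ with probability at least some fixed $p_1>0$. With $n(w)=|v|$, the left side of \eqref{step} is at most
\[
C+\big(\E e^{\vartheta\sum\chi}-p_1\big)W_P(w)^\vartheta,
\]
and the factor in parentheses is at most $1-p_1/2$ for small $\vartheta$.

\medskip
This proves \eqref{step}. Put $\lambda=\lambda_0^{1/n_1}$. For $n\le n_1$, the expectation in the statement is at most $C'\lambda^nW_P(w)^\vartheta$. For larger $n$, condition on the first $n(w)$ letters and use \eqref{step}. By induction on $n$, the expectation is at most $C'\lambda^nW_P(w)^\vartheta+CC'\sum_{k<n}\lambda^k$.
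\end{proof}

With $dp$ the normalized Lebesgue measure on $\B$, put
\[
Z^+(w)=W_\B(w)^\vartheta+\int_\B W_{\{p\}}(w)^\vartheta\,dp.
\]
This function satisfies the same drift inequality. Let $Z^-$ be its mirror image, in which $p$ and $q$ are exchanged and letters are added on the left. Call a nonempty word {\bf $\Lambda$-regular} if $Z^+(w)\le\Lambda$ and $Z^-(w)\le\Lambda$. Write $[w]$ for the set of one-sided sequences beginning with $w$.

\begin{lemma}\label{UNI}
For each $\Lambda$ there are $c_1,D_0>0$ and finite sets $\mathcal V^-,\mathcal V^+$, each consisting of words of equal length, with the following property. If $w$ is $\Lambda$-regular and $D(w)\le D_0$, then there are $u_1,u_2\in\mathcal V^-$ and $v_1,v_2\in\mathcal V^+$ such that
\[
c_1D(w)\le\Big|\sum_{k,l=1}^2(-1)^{k+l}\tau_N(uu_k\omega_l)\Big|\le CD(w)
\]
for every word $u$ and all $\omega_l\in[wv_l]$. Here $N=|uu_k|$.
\end{lemma}

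\begin{proof}
Write $D=D(w)$; constants may depend on $\Lambda$. The bounds on $W_\B$ and its mirror image show that $H_w$ is $CD$-Lipschitz in each variable. The mirror bound also gives a point $q^*$ with $\|H_w(p,q^*)\|\ge cD$ for all $p$.

Let $I^-(wo)$ be the ball given by the mirror image of Lemma \ref{steer}. The integral term in $Z^+$ provides a point $p_0$, in the concentric ball of half the radius, with $W_{\{p_0\}}(w)\le C$. Consequently
\[
\|H_w(p_0,q)\|\ge c\|H_w(p_0,q^*)\|\ge c'D\qquad\text{for all }q.
\]
Let $q_0$ be the centre of $I(w^{-1}o)$, and choose unit vectors $e,e'$ with $|H_w(p_0,q_0)(e,e')|\ge c'D$.

For small $t$, apply Lemma \ref{steer}(2) and its mirror image with $\delta=t^2$. We obtain $u_1,u_2$ that place the points $z((uu_k)^{-1}o,wo)$ within $t^2$ of $p_0$ and $p_0+te$. We also obtain $v_1,v_2$ that place the points $z(w^{-1}o,w^{-1}\eta(\omega_l))$ within $t^2$ of $q_0$ and $q_0+te'$. By \eqref{roof} and Lemma \ref{expansion}, the alternating sum equals
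\[
t^2H_w(p_0,q_0)(e,e')+O(t^3D)+O(D^2).
\]
Fix $t$ small, and then $D_0$.
\end{proof}

\subsection*{Regular words at a prescribed scale}

For $\theta\in(0,1)$ call $w$ {\bf $\theta$-minimal} if $D(w)\le\theta$ and no proper prefix of $w$ has this property. Let $j(i)$ be the integer for which $w_{i,j(i)}$ is $\theta$-minimal. By \eqref{contract}, $j(i)$ is nondecreasing in $i$, and $j(i)-i\le C\log(2/\theta)$. Call $w$ {\bf good} if it is $\theta$-minimal and $\Lambda$-regular, and $D(w)\ge\theta/\Lambda$.

\begin{proposition}\label{many}
There are $\Lambda,C,c$, independent of $\theta$, such that the following holds for $n\ge C\log(2/\theta)$. Outside a set of measure $Ce^{-cn}$, the word $w_{i,j(i)}$ is good for at least $n/2$ indices $i\in[1,n]$.
\end{proposition}

\begin{proof}
We may assume $j(n)\le2n$. Write $Z(i,j)=Z^+(w_{i,j})$, and choose $L$ with $C\lambda^L\le1/2$ in Proposition \ref{drift}. The process
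\[
Y_0(i,j)=\sum_{k=0}^{L-1}2^{k/L}\,\E[Z(i,j+k)\mid\F_j]
\]
satisfies $Z\le Y_0\le CZ$ and $\E[Y_0(i,j+1)\mid\F_j]\le2^{-1/L}Y_0(i,j)+C$. Put
\[
Y(i,j)=Y_0(i,j)+\tfrac12(1-2^{-1/L})Y_0(i,j-1),\qquad Y_0(i,i-1)=0.
\]
Then $Z(i,j)$ and, for $j>i$, $Z(i,j-1)$ are at most $CY(i,j)$. There are $\lambda_1<1$ and $\Lambda_0$ such that $Y(i,i)\le\Lambda_0$ and
\begin{equation}\label{super}
\E[Y(i,j+1)\mid\F_j]\le\lambda_1\max\{Y(i,j),\Lambda_0\}.
\end{equation}

Let $\Lambda_1>\Lambda_0$. An {\it excursion} is a triple $(i,k,j)$ with $1\le i\le k<j\le2n$ such that
\[
Y(i,k)\le\Lambda_0,\qquad Y(i,t)>\Lambda_0\ \text{ for }k<t\le j,\qquad Y(i,j)>\Lambda_1.
\]
Its length is $j-k$. By \eqref{super} and Markov's inequality, a given triple is an excursion with probability at most $(\Lambda_0/\Lambda_1)\lambda_1^{j-k}$, conditionally on $\F_k$. This event is $\F_j$-measurable.

A {\it chain} is a sequence of excursions $(i_l,k_l,j_l)$ with $i_l\le i_{l+1}$ and $j_l\le k_{l+1}$. There are at most $\binom{4n}m^3$ candidates for a chain with $m$ terms. Given $\delta>0$, the probability that some chain has total length at least $\delta n$ is thus at most
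\begin{equation}\label{chains}
\lambda_1^{\delta n}\sum_m\binom{4n}m^3\Big(\frac{\Lambda_0}{\Lambda_1}\Big)^m\le\lambda_1^{\delta n}\Big(1+(\Lambda_0/\Lambda_1)^{1/3}\Big)^{12n}.
\end{equation}
This is exponentially small once $\Lambda_1$ is large in terms of $\delta$. The same holds for the mirror process $Y^-$.

Call $i\in[1,n]$ {\it right-bad} if $Y(i,j(i))>\Lambda_1$. Take the largest right-bad index $i_0$, and its excursion $(i_0,k,j)$ with $j=j(i_0)$. If $i\le i_0$ and $j(i)>k$, then \eqref{contract} and \eqref{lower} give
\[
\theta<D(w_{i,k})\le4^{i-i_0}D(w_{i_0,k})\le C4^{i-i_0}e^{C_0\ell(w_{k,j})}\theta.
\]
So there are at most $C_1\ell(w_{k,j})$ such indices $i$, where $C_1$ does not depend on $\Lambda_1$. Discard them and repeat with the largest remaining right-bad index. This produces a chain. If the chain has total length less than $\delta n$, then for any $\ell_*$ the number of right-bad indices is at most
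\[
C_1\ell_*\delta n+C_1\sum_{t=1}^{2n}\ell(a_t)\mathbf 1_{\{\ell(a_t)>\ell_*\}}.
\]
By \eqref{moment} and the exponential Markov inequality, we can fix $\ell_*$ so that the second term is at most $n/8$ outside an exponentially small set. Then fix $\delta\le1/4$ with $C_1\ell_*\delta\le1/8$, and choose $\Lambda_1$ accordingly.

Call $i$ {\it left-bad} if $Y^-(i,j(i))>\Lambda_1$. The smallest left-bad index $i$ is the end of a mirror excursion, which has the fixed right endpoint $j(i)$ and runs over an interval $[i,k)$. Repeat with the smallest left-bad index that is at least $k$. As $j(\cdot)$ is monotone, we obtain a mirror chain whose intervals cover all left-bad indices. By \eqref{chains}, there are at most $n/4$ of these outside an exponentially small set.

For each of the remaining indices, at least $n/2$ in number, $Z^\pm(w_{i,j(i)})$ and $Z^+(w_{i,j(i)-1})$ are bounded. So is the length of the last letter, which is at most $\Theta(w_{i,j(i)})$. By \eqref{lower},
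\[
D(w_{i,j(i)})\ge cD(w_{i,j(i)-1})>c\theta.
\]
Thus these words are good if $\Lambda$ is large.
\end{proof}

\section{The proof of the exponential mixing property}\label{mixing}

The one-sided marginal of $\nu$ is $\varrho\,d\mu_o$, where $\varrho(\eta)$ is a multiple of $\int_Ue^{-h\langle\xi,\eta\rangle}d\mu_o(\xi)$. Regard $\varrho$ as a function on $\A^{\mathbb N}$ and define
\[
\pp_n(u\omega)=e^{-h\tau_n(u\omega)}\frac{\varrho(u\omega)}{\varrho(\omega)},\qquad
\cL_s^n\psi(\omega)=\sum_{|u|=n}\pp_n(u\omega)e^{-s\tau_n(u\omega)}\psi(u\omega).
\]
Then $\cL=\cL_0$ is the transfer operator of $(\sigma,\nu)$. We have $\cL1=1$ and $\pp_n(u\omega)\asymp\nu[u]$. Let $\omega\wedge\omega'$ be the longest common prefix of $\omega$ and $\omega'$. By \eqref{roof} and Lemma \ref{expansion},
\begin{equation}\label{distortion}
|\tau_n(u\omega)-\tau_n(u\omega')|+|\log\pp_n(u\omega)-\log\pp_n(u\omega')|\le CD(\omega\wedge\omega').
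\end{equation}

\begin{proposition}\label{dolgopyat}
For each $b_0>0$ there are $C,c>0$ with the following property. If $b\in\mathbb R$, $|b|\ge b_0$, and $G$ depends only on the first $m+m'$ letters, then for all $n\ge0$
\[
\|\cL_{ib}^{n+m}\cL^{m'}G\|_{L^2(\nu)}\le C(2+|b|)^Ce^{-cn}\|G\|_{L^1(\nu)}.
\]
\end{proposition}

\begin{proof}
Put $\sd(\omega,\omega')=|b|D(\omega\wedge\omega')$, with $\sd(\omega,\omega)=0$. Adding a letter on the left multiplies $\sd$ by at most $1/4$. The left side of \eqref{distortion}, with its first term multiplied by $|b|$, is at most $K_1\sd$, for some $K_1$ depending on $b_0$. Put $A_1=16K_1$. Say that $\Psi>0$ {\it controls} $\psi$ if $|\psi|^2\le\Psi$ and, whenever $A_1\sd(\omega,\omega')\le1$,
\begin{equation}\label{control}
|\log\Psi(\omega)-\log\Psi(\omega')|\le A_1\sd,\qquad|\psi(\omega)-\psi(\omega')|\le A_1\sd\sqrt{\Psi(\omega)}.
\end{equation}
In that case Jensen's inequality gives $|\cL_{ib}\psi|^2\le\cL\Psi$. Estimating term by term, the pair $(\cL_{ib}\psi,\cL\Psi)$ satisfies both inequalities in \eqref{control} with the better constant $A_1/4+4K_1=A_1/2$. Similarly, for $G\neq0$, the function $\psi_0=\cL_{ib}^m\cL^{m'}G$ is controlled by the constant $\Psi_0=(C\|G\|_{L^1})^2$. Put $\psi_k=\cL_{ib}^k\psi_0$.

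Take $\Lambda$ from Proposition \ref{many} and the corresponding data from Lemma \ref{UNI}. Fix $\delta>0$ so small that $A_1\delta\le1$, $\delta<b_0\min(D_0,1)$, and $C\delta\le1$ for the upper constant $C$ in that lemma. We use good words at the scale $\theta=\delta/|b|$. We shall choose $N,\varepsilon',\varepsilon$, in this order and independently of $b$, and construct functions
\[
\Psi_k=(1-\varepsilon\mathbf 1_{\mathcal E_k})\cL\Psi_{k-1}
\]
that control $\psi_k$. For $k<N$ the set $\mathcal E_k$ is empty. For $k\ge N$ it is a union of cylinders $[wv]$, one for each good word $w$, with $v=v(w,k)\in\mathcal V^+$.

By \eqref{lower}, all such cylinders satisfy $|b|D(wv)\ge c_2$ for a fixed $c_2>0$. So $\sd\ge c_2$ between any point of $\mathcal E_k$ and any point of its complement. If $\varepsilon\le\min(1/2,A_1c_2/4)$, the pair $(\psi_k,\Psi_k)$ therefore satisfies \eqref{control}. It remains to choose $\mathcal E_k$ so that $|\psi_k|^2\le\Psi_k$ on $\mathcal E_k$.

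\medskip
{\it Cancellation.} Let $k\ge N$, let $w$ be good, and put $\overline\Psi=\cL^N\Psi_{k-N}$. Take $u_1,u_2,v_1,v_2$ from Lemma \ref{UNI}, and extend $u_1,u_2$ on the left by copies of $a_*$ to length $N$. We claim that
\begin{equation}\label{gain}
|\psi_k|^2\le(1-\varepsilon')\overline\Psi\quad\text{on }[wv_1]\text{ or on }[wv_2].
\end{equation}
Suppose this fails at $\omega_1\in[wv_1]$ and at $\omega_2\in[wv_2]$. With $\zeta_u(\omega)=e^{-ib\tau_N(u\omega)}\psi_{k-N}(u\omega)$, we have the identity
\[
\overline\Psi(\omega)-|\psi_k(\omega)|^2=\sum_{|u|=N}\pp_N(u\omega)\Big(|\zeta_u(\omega)-\psi_k(\omega)|^2+\Psi_{k-N}(u\omega)-|\zeta_u(\omega)|^2\Big).
\]
Each summand is nonnegative, and the weights of $u_1,u_2$ are at least some $p_N>0$ depending only on $N$. If $\varepsilon'/p_N$ is small, it follows for $j,l\in\{1,2\}$ that
\[
\zeta_{u_j}(\omega_l)=\psi_k(\omega_l)\Big(1+O\big(\sqrt{\varepsilon'/p_N}\big)\Big),\qquad\Psi_{k-N}(u_j\omega_l)\le2|\psi_{k-N}(u_j\omega_l)|^2.
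\]
By the second relation and \eqref{control},
\[
\psi_{k-N}(u_j\omega_2)/\psi_{k-N}(u_j\omega_1)=1+O\big(A_14^{-N}|b|D(w)\big).
\]
Let $\Delta$ be the alternating sum in Lemma \ref{UNI}. Forming the alternating product of the four numbers $\zeta_{u_j}(\omega_l)$ gives
\[
|e^{-ib\Delta}-1|\le C\sqrt{\varepsilon'/p_N}+CA_14^{-N}|b|D(w).
\]
On the other hand $|b\Delta|\le1$, so the left side is at least $c_1|b|D(w)/2$. Since $|b|D(w)\ge\delta/\Lambda$, this is a contradiction for $N$ large and then $\varepsilon'$ small. This proves \eqref{gain}.

Let $v(w,k)$ be the word that \eqref{gain} provides, and decrease $\varepsilon$ so that $(1-\varepsilon)^N\ge1-\varepsilon'$. Then $\Psi_k\ge(1-\varepsilon)^N\overline\Psi\ge|\psi_k|^2$ on $\mathcal E_k$. The construction is complete.

\medskip
{\it Counting the gains.} By duality,
\begin{equation}\label{product}
\int|\psi_n|^2d\nu\le\int\Psi_n\,d\nu=\Psi_0\int\prod_{i=1}^n(1-\varepsilon\mathbf 1_{\mathcal E_i}\circ\sigma^i)\,d\nu .
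\end{equation}
Let $I_j\in\F_j$ be the event that $w_{i,j}$ is good for some $i\in[N,n]$. By \eqref{contract}, at most $1+\log_4\Lambda$ indices $i$ can serve for a given $j$. Let $n\ge C\log(2+|b|)$ with $C$ large. By Proposition \ref{many}, at least $c_3n$ of the events $I_j$ occur outside a set of measure $Ce^{-cn}$, for a fixed $c_3>0$.

On $I_j$ take the least such $i$, and let $I_j'\subset I_j$ be the event that the letters following $a_j$ spell $v(w_{i,j},i)$. Different events $I_j'$ contribute different factors $1-\varepsilon$ to \eqref{product}. If $L$ is the length of the words in $\mathcal V^+$, then $I_j'\in\F_{j+L}$. By \eqref{gibbs}, $\nu(I_j'\mid\F_j)\ge p_2\mathbf 1_{I_j}$ for a fixed $p_2>0$. Hence the product of
\[
(1-\varepsilon\mathbf 1_{I_j'})(1-\varepsilon p_2)^{-\mathbf 1_{I_j}}
\]
over the $j$ in any one residue class modulo $L$ has expectation at most $1$. When $c_3n$ of the events $I_j$ occur, some class contains at least $c_3n/L$ of them. So \eqref{product} is at most
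\[
\Psi_0\big(Ce^{-cn}+L(1-\varepsilon p_2)^{c_3n/L}\big).
\]
For smaller $n$ the proposition follows from $|\psi_n|^2\le\Psi_0$.
\end{proof}

We need two standard analytic facts. The first concerns the Lipschitz functions for the metric $4^{-|\omega\wedge\omega'|}$. By \eqref{moment} and \eqref{distortion}, $\cL_s$ is a holomorphic family of operators on this space near $s=0$. The operator $\cL$ belongs to a Gibbs--Markov map with full branches, so its eigenvalue $1$ is simple and the rest of its spectrum lies in a smaller disc \cite{AD}. By perturbation theory, for small $|s|$,
\begin{equation}\label{perturb}
\cL_s^n=\lambda(s)^n\,e_s\otimes\nu_s+O(e^{-cn}),\qquad\nu_s(e_s)=1,\quad\lambda(0)=1,\quad\lambda'(0)=-\textstyle\int\tau\,d\nu\ne0.
\end{equation}
The second allows us to leave the imaginary axis.

\begin{lemma}\label{strip}
Let $J_n$, $n\geq1$, be holomorphic and bounded by $C^n$ on $|\re s|\le s_0$. Suppose $|J_n(ib)|\le C(2+|b|)^Ce^{-cn}$ for $|b|\ge b_0$. Then there is $s_1>0$ such that $|J_n(s)|\le C'(2+|s|)^Ce^{-cn/2}$ for $|\re s|\le s_1$ and $|\im s|\ge2b_0$.
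\end{lemma}

\begin{proof}
Apply the two-constants theorem in the two half-discs of radius $\min(s_0,b_0)$ centred at $i\im s$. The harmonic measure of the diameter, seen from $s$, tends to $1$ as $\re s\to0$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{A}.}
We may assume that $f_1,f_2$ have H\"older norm at most $1$ and that $\int f_1\,d\mu_{\max}=0$. Let $\mathcal K(t)=\int f_1\cdot(f_2\circ\phi^t)\,d\mu_{\max}$, and put
\[
G_s(\omega)=\int_0^{\tau(\omega)}e^{st}f_1(\phi^t\pi\omega)\,dt,\qquad F_s(\omega)=\int_0^{\tau(\omega)}e^{-st}f_2(\phi^t\pi\omega)\,dt.
\]
Split the Laplace transform $\widehat{\mathcal K}$ according to the number of returns. For $\re s>0$,
\[
\widehat{\mathcal K}(s)\int\tau\,d\nu=J_0(s)+\sum_{n\ge1}J_n(s),\qquad J_n(s)=\int G_s\,e^{-s\tau_n}\,(F_s\circ\sigma^n)\,d\nu.
\]
Here $J_0$ accounts for pairs of times with no return between them. By \eqref{moment}, on some strip $|\re s|\le s_0$ all these functions are holomorphic, $J_0$ is bounded, and $|J_n|\le C^n$ for $n\geq1$.

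Suppose $\omega,\omega'$ have the same letters at the places $-k<i\le k$. By \eqref{contract} and its mirror image, the two geodesics cross $\B$ at points, and with velocities, that differ by $O(4^{-k})$. By \eqref{bus} and \eqref{distortion}, the same bound holds for $d(\pi\omega,\pi\omega')$ and $|\tau(\omega)-\tau(\omega')|$. Since $\phi^t$ is $e^{Ct}$-Lipschitz,
\[
|F_s(\omega)-F_s(\omega')|\le C\ell(a_1)e^{s_0\ell(a_1)}\min\{1,e^{C\ell(a_1)}4^{-k}\}^\alpha\le Ce^{2s_0\ell(a_1)}e^{-ck},
\]
and likewise for $G_s$. Take $s_0$ small and use conditional expectations to write
\[
G_s=\sum_{j\ge1}G_{s,j},\qquad F_s=\sum_{k\ge1}F_{s,k},\qquad\|G_{s,j}\|_{L^4}+\|F_{s,j}\|_{L^4}\le Ce^{-cj}.
\]
Here the terms with index $j$ are holomorphic in $s$ and depend only on $a_{1-j},\dots,a_j$.

Let $J_{n,j,k}$ be the corresponding term of $J_n$. H\"older's inequality and \eqref{moment} give
\begin{equation}\label{trivial}
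|J_{n,j,k}(s)|\le Ce^{-c(j+k)+C|\re s|n}.
\end{equation}
For $n\ge j+k$ we also have
\begin{equation}\label{onesided}
J_{n,j,k}(s)=\int(\cL_s^{n-j-k}\psi_j)\,\Phi_k\,d\nu,
\end{equation}
where $\psi_j=\cL_s^j\cL^j(G_{s,j}\circ\sigma^j)$ and $\Phi_k=e^{-s\tau_k}F_{s,k}\circ\sigma^k$ are one-sided functions.

For small $|s|$, \eqref{moment} and \eqref{distortion} bound the Lipschitz norm of $\psi_j$ by $Ce^{-cj/2}$, and $\|\Phi_k\|_{L^1}$ by $Ce^{-ck/2}$. Sum \eqref{trivial} over $n<j+k$, and sum \eqref{onesided} over the other $n$ using \eqref{perturb}. This shows that, on some disc $|s|\le4b_0$, the function $(1-\lambda(s))\widehat{\mathcal K}(s)$ is holomorphic and bounded, while $1-\lambda(s)$ vanishes only at $0$, to first order. By ergodicity, $s\widehat{\mathcal K}(s)\to0$ as $s\downarrow0$. So $\widehat{\mathcal K}$ is holomorphic on this disc, and uniformly bounded there by the maximum principle.

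With this $b_0$, apply Proposition \ref{dolgopyat} to \eqref{onesided}, and use \eqref{trivial} when $n<j+k$. Summing over $j$ and $k$ gives $|J_n(ib)|\le C(2+|b|)^Ce^{-cn}$ for $|b|\ge b_0$. By Lemma \ref{strip}, $\widehat{\mathcal K}$ extends holomorphically to a half-plane $\re s\ge-s_1$, where it is bounded by $C(2+|s|)^C$.

Let $\chi_\delta$ be a fixed smooth probability density on $[0,1]$, rescaled to $[0,\delta]$. In the inversion formula for $\mathcal K*\chi_\delta$, move the contour to $\re s=-s_1$. For $t\ge1$ this gives $|\mathcal K*\chi_\delta(t)|\le C\delta^{-C}e^{-s_1t}$. The H\"older continuity of $f_2$ gives $|\mathcal K-\mathcal K*\chi_\delta|\le C\delta^\alpha$. Taking $\delta=e^{-ct}$ with $c$ small finishes the proof. \qed

\section{The number of closed geodesics}\label{counting}

\noindent\emph{Proof of Theorem \ref{B}.}
A word $w$ of length $n$ defines a periodic sequence $w^\infty$. Its geodesic $(\xi,\eta)\in\overline U\times\overline V$ is an axis of $w$, with translation length $t(w)=\tau_n(w^\infty)$. Put
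\[
\mathcal Z_n(s)=\sum_{|w|=n}e^{-(h+s)t(w)}=\sum_{|w|=n}\pp_n(w^\infty)e^{-s\tau_n(w^\infty)}.
\]
These functions are holomorphic and bounded by $C^n$ on a strip about the imaginary axis. For $m\le n$ and arbitrary points $\omega_u\in[u]$, \eqref{distortion} gives
\begin{equation}\label{ruelle}
\mathcal Z_n(s)=\sum_{|u|=m}\cL_s^n\mathbf 1_{[u]}(\omega_u)+O\big((1+|s|)4^{-m}e^{C|\re s|n}\big).
\end{equation}

First let $|s|$ be small and $m=\lfloor n/2\rfloor$. Put $\tilde e_s=\sum_ue_s(\omega_u)\mathbf 1_{[u]}$. In the Lipschitz norm,
\[
\sum_u\|\cL_s^m\mathbf 1_{[u]}\|\le Ce^{C|s|m},\qquad\|\cL_s^m(\tilde e_s-e_s)\|\le C4^{-m}e^{C|s|m}.
\]
Applying \eqref{perturb} to $\cL_s^{n-m}$, we find, on some disc $|s|\le4b_0$,
\[
\mathcal Z_n(s)=\lambda(s)^{n-m}\nu_s(\cL_s^m\tilde e_s)+O(e^{-cn})=\lambda(s)^n+O(e^{-cn}).
\]

Next let $s=ib$ with $|b|\ge b_0$, and average \eqref{ruelle} over $\omega_u\in[u]$. The function $\psi=\nu[u]^{-1}\cL_{ib}^n\mathbf 1_{[u]}$ is bounded by $C$, and Proposition \ref{dolgopyat} bounds its $L^2$ norm. So for $\varepsilon\in(0,1)$,
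\[
\int_{[u]}|\psi|\,d\nu\le\min\{C\nu[u],\|\psi\|_{L^2}\}\le C\nu[u]^{1-\varepsilon}(2+|b|)^Ce^{-c\varepsilon(n-m)}.
\]
For a small fixed $\varepsilon$, Lemma \ref{gap} gives $\sum_{|u|=m}\nu[u]^{1-\varepsilon}\le C^m$. Taking $m$ to be a small multiple of $n$ yields $|\mathcal Z_n(ib)|\le C(2+|b|)^Ce^{-cn}$.

Now consider the nondecreasing function
\[
\mathcal N(T)=\sum_{t(w)\le T}\frac{t(w)}{|w|},\qquad\text{for which}\quad\int e^{-(h+s)T}d\mathcal N(T)=-\sum_{n\ge1}\frac{\mathcal Z_n'(s)}n .
\]
By the two estimates above, Lemma \ref{strip} and Cauchy's inequality, this transform is $1/s$ plus a function that is holomorphic and of polynomial growth on $\re s\ge-s_1$, for some $s_1\in(0,h)$. Smoothing and moving the contour as before gives
\[
\mathcal N*\chi_\delta(T)=h^{-1}e^{hT}(1+O(\delta))+O(\delta^{-C}e^{(h-s_1)T}).
\]
By monotonicity, $\mathcal N(T)=h^{-1}e^{hT}+O(e^{(h-c)T})$. Partial summation gives
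\begin{equation}\label{words}
\sum_{t(w)\le T}\frac1{|w|}=\int_2^{e^{hT}}\frac{du}{\log u}+O(e^{(h-c)T}).
\end{equation}
The left side counts words up to cyclic permutation, with weight $1$ except for proper powers. These contribute only $O(T^Ce^{hT/2})$.

It remains to compare cyclic words with free homotopy classes. A closed geodesic having a lift in $B$ has rank $1$, so by (G3) it is the only closed geodesic in its class. Such geodesics, with their iterates, correspond bijectively to the cyclic words whose axis lies in $B$. Every other class is represented by an avoiding element, so these classes are negligible by Lemma \ref{gap}.

Finally, suppose the axis $(\xi,\eta)$ of a word $w$ visits some $\gamma$. Then it visits $\gamma_\pm=w^{\pm k}\gamma$ for all $k$. For large $k$, a nearby geodesic of $B$ visits $\gamma_-,1,\gamma_+$ in this order. So $\gamma_+$ and $\gamma_-^{-1}$ are returns, and Proposition \ref{nice} gives $\xi\in\gamma_-U\subset U$ and $\eta\in\gamma_+V\subset V$. Thus a word whose axis is not in $B$ has an axis with no visits, and is an avoiding element. These words are also negligible by Lemma \ref{gap}, and the theorem follows from \eqref{words}. \qed

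\end{document}
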